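# Capillary Stokes flow in the plane: a sharp maximum principle for the slope, global regularity, and finite-time breakdown

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two Stokes fluids of equal viscosity in the plane, separated by a graph that carries surface tension. We find the exact threshold $L_*\in(0.9004,0.9009)$ up to which the slope obeys a maximum principle. Every $H^1$ interface with Lipschitz constant below $L_*$ has a global solution, which is smooth for positive times and flattens. We prove local well-posedness for arbitrary $H^1$ data with uniformly continuous slope, and a scale-invariant continuation criterion. We also construct smooth, compactly supported data whose slope blows up in finite time.

## 1. Introduction

Let $y=f(x,t)$ be the interface and $\theta=\arctan f'$ its tangent angle. Rescale time so that the ratio of surface tension to viscosity is $4\pi$. Matioc and Prokert [1] reduced the free boundary problem to

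$$f_t=\Psi(f):=v_2-f'v_1,\qquad v(x)=-\mathrm{PV}\!\int_{\mathbb R}\partial_y\big[G(y-x,f(y)-f(x))\big]\,g(y)\,dy. \tag{1.1}$$

Here $G(w)=-\log|w|\,\mathrm{Id}+w\otimes w/|w|^2$ and $g=(\cos\theta-1,\sin\theta)$. The scaling $f\mapsto\lambda^{-1}f(\lambda x,\lambda t)$ preserves the equation and $\|f'\|_\infty$.

### Previous results

Write $H^\infty=\bigcap_kH^k(\mathbb R)$ and fix $\gamma\in(3/2,2)$.

**Theorem MP** ([1, Section 3]). *The map $\Psi:H^\gamma\to H^{\gamma-1}$ is smooth. Every $f_0\in H^\gamma$ has a unique maximal solution in $C([0,T_+),H^\gamma)\cap C^1([0,T_+),H^{\gamma-1})$. These solutions form a semiflow and belong to $C^\infty((0,T_+),H^\infty)$. If $T_+<\infty$, then $\|f(t)\|_{H^\gamma}$ is unbounded.*

We also use [1, Lemma 3.1(i)]. With $q=(f(y)-f(x))/(y-x)$, the operators

$$B_n(f)\varphi(x)=\mathrm{PV}\!\int\frac{q^n}{(1+q^2)^2}\,\frac{\varphi(y)}{x-y}\,dy \tag{1.2}$$

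are bounded on $L^2$, with norms controlled by $n$ and $\|f'\|_\infty$. The velocity $v$ is a linear combination of the terms $B_n(f)g_j$ and $B_n(f)(f'g_j)$, $n\le3$.

Theorem MP has been extended to unequal viscosities, one phase, and periodic interfaces [2, 3], always in subcritical Sobolev spaces and with the same continuation criterion. The global results for graphs that I know of are perturbative. Badea and Duchon [4] treat small data in a space of Fourier transforms of measures. Böhme and Matioc [3] treat periodic data that are small in $H^\gamma$.

More is known for related equations. Cameron [5] proved global well-posedness of the Muskat problem for slopes below $1$. Tong and Wei [6] proved it for closed Hookean strings in Stokes flow (the Peskin problem) under a medium-size geometric condition, and extended their extremum principles to more general tension laws. For critical local theories of the Muskat and Peskin problems, see [7] and its references.

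### New results

For $0\le b\le\omega\le\pi/2$ put $\zeta=\omega-b$ and

$$F_\omega(b)=\cos3b\,\sin^2\zeta+\cos(b-2\zeta)\sin b\,\sin\zeta+\tfrac12\sin b\,\cos2\zeta\,\sin\omega .$$

Let $\omega_*$ be the largest $\omega\le\pi/2$ such that $F_\omega\ge0$ on $[0,\omega]$, and let $L_*=\tan(\omega_*/2)$. We will show that

$$84^\circ<\omega_*<84.04^\circ,\qquad 0.9004<L_*<0.9009. \tag{1.3}$$

Let $\mathcal X=H^1\cap W^{1,\infty}$, and let $\mathcal X_0$ be the closed subspace of functions with uniformly continuous derivative. For $0<\ell\le\infty$ define

$$\operatorname{osc}_\ell f=\operatorname*{ess\,sup}_{|x-y|\le\ell}|\theta(x)-\theta(y)|,\qquad \operatorname{osc}_0f=\lim_{\ell\to0}\operatorname{osc}_\ell f .$$

A *solution* on $[0,T)$ is a function $f\in C([0,T),H^1)\cap C^\infty((0,T),H^\infty)$ that satisfies (1.1) for $t>0$ and has $\|f'(t)\|_\infty$ locally bounded on $[0,T)$. It is an *$\mathcal X_0$-solution* if also $f\in C([0,T),\mathcal X_0)$.

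**Theorem 1 (critical well-posedness).**

(a) *Every $f_0\in\mathcal X$ with $\operatorname{osc}_0f_0<\omega_*$ has a solution on some interval $[0,T)$.*

(b) *Every $f_0\in\mathcal X_0$ has a unique maximal $\mathcal X_0$-solution, defined on an interval $[0,T_+)$. For $T<T_+$, it depends continuously on $f_0$ in $C([0,T],\mathcal X_0)$. For $f_0\in H^\gamma$ it is the solution of Theorem MP.*

(c) *If $T_+<\infty$, then either $\limsup_{t\uparrow T_+}\|f'(t)\|_\infty=\infty$, or $\limsup_{t\uparrow T_+}\operatorname{osc}_\ell f(t)\ge\omega_*$ for every $\ell>0$.*

**Theorem 2 (global regularity).** *Let $f_0\in\mathcal X$ and $\operatorname{osc}_\infty f_0\le\omega<\omega_*$; this covers every $f_0\in\mathcal X$ with $\|f_0'\|_\infty\le0.9$. Then there is a solution on $[0,\infty)$ for which $\sup f'(t)$ is nonincreasing and $\inf f'(t)$ is nondecreasing. It satisfies*

$$\|\partial_x^{k+1}f(t)\|_\infty\le\frac{C_k}{t^k}\quad(k\ge1),\qquad \|f''(t)\|_2\le\frac{C\|f_0'\|_2}{t},\qquad \|f'(t)\|_\infty\le\frac{C\|f_0'\|_2}{\sqrt t},$$

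*with constants depending only on $\omega$ and $k$. For $f_0\in\mathcal X_0$, global existence and monotonicity also hold when $\operatorname{osc}_\infty f_0=\omega_*$. In particular, $T_+=\infty$ in Theorem MP whenever $\|f_0'\|_\infty\le L_*$.*

**Theorem 3 (sharpness and breakdown).**

(a) *For every $L>L_*$ there is $f_0\in C_c^\infty(\mathbb R)$ with $\|f_0'\|_\infty=L$ and $\|f'(t)\|_\infty>L$ for all small $t>0$.*

(b) *There is $f_0\in C_c^\infty(\mathbb R)$ with $T_+<\infty$. The curvature of its solution stays bounded, while $\|f'(t)\|_\infty\to\infty$ as $t\uparrow T_+$.*

The constant $L_*$ is optimal for the maximum principle. We do not claim that it is optimal for global existence, and we do not claim uniqueness for data with corners.

The main new idea is a calibration (Section 3). At a maximum of $\theta$, the integrand in the equation for $\theta$ changes sign. Adding an explicit exact derivative restores the sign, up to the optimal threshold.

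Several other ideas are borrowed. The formulas (2.2)–(2.3) are constant-tension analogues of formulas in [6]. Proposition 4.1 uses the modulus-of-continuity method of Kiselev, Nazarov and Volberg [8], in the self-similar form used in [5]. Lemma 4.2 follows the nonlinear maximum principles of [9]. Starting near a vertical tangent to obtain breakdown is the strategy of [10].

## 2. The equation for the tangent angle

Let $f\in H^\infty$ and identify $\mathbb R^2$ with $\mathbb C$. Parametrize the graph by arclength as $z(s)$, and put

$$\tau=z_s=e^{i\theta},\qquad \kappa=\theta_s,\qquad M_k=\|\partial_s^k\theta\|_\infty .$$

Throughout, $\Theta\in[\pi/2,\pi)$ is a bound for the oscillation of $\theta$, and constants may depend on $\Theta$.

For fixed $s$ and $h\ne0$, write $w=z(s+h)-z(s)=re^{i\beta}$, where $r$ has the sign of $h$ and $\inf\theta\le\beta\le\sup\theta$. Put

$$a=\theta(s+h)-\beta,\qquad b=\theta(s)-\beta .$$

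Then

$$|h|\cos(\Theta/2)\le|r|\le|h|,\qquad \partial_hr=\cos a,\qquad \partial_hb=-\frac{\sin a}{r}. \tag{2.1}$$

The constant in $g=\tau-1$ contributes nothing to (1.1), since $G(w(h))-G(w(-h))\to0$ as $h\to0$ and as $h\to\infty$. By (2.1), $-\partial_h[G(w)]\tau(s+h)=r^{-1}\cos(2a)e^{i\beta}$. Hence, with principal values at zero and infinity,

$$v=\mathrm{PV}\!\int\mathcal K(w,\tau(s+h))\,dh,\qquad \mathcal K(w,\tau)=\frac12\Big(\frac{\tau^2}{w}+\frac{\bar\tau^2w}{\bar w^2}\Big). \tag{2.2}$$

The $s$-derivative of the integrand equals its $h$-derivative plus

$$-D_w\mathcal K\,[\tau(s)]=\tau(s)\,r^{-2}\big(i\sin2a+e^{-2i(a+b)}\big).$$

The $h$-derivative integrates over $|h|>\varepsilon$ to $-2\tau(s)/\varepsilon+O(\varepsilon)$. Therefore $\bar\tau v_s=E+iN$, where

$$N=-2\,\mathrm{PV}\!\int\frac{\sin b\,\cos(2a+b)}{r^2}\,dh,\qquad E=\int\Big(\frac{\cos(2a+2b)}{r^2}-\frac1{h^2}\Big)dh. \tag{2.3}$$

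For a solution, let $D_t=\partial_t+v_1\partial_x$ be the derivative along particles of the interface. Then

$$D_t\theta=N,\qquad D_t(ds)=E\,ds,\qquad D_t\partial_s=\partial_sD_t-E\partial_s. \tag{2.4}$$

### Linear part and remainder

Both $N$ and $E$ depend only on $\vartheta(h)=\theta(s+h)-\theta(s)$. Call a Borel function $\vartheta$ *admissible* if its oscillation is at most $\Theta$ and $\vartheta(h)=ph+O(h^2)$ near $0$ for some $p$. Define $N[\vartheta]$ by (2.3), applied at $s=0$ to the curve with tangent angle $\vartheta$. Note that $N[-\vartheta]=-N[\vartheta]$.

For $u:[0,1]\to\mathbb R$ with oscillation at most $\Theta$, put $Z=\int_0^1e^{iu}$ and

$$\mathcal R(u)=2\operatorname{Im}Z\,\operatorname{Re}\big(e^{2iu(1)}Z^{-3}\big)-2\int_0^1u,\qquad \mathcal E(u)=\operatorname{Re}\big(e^{2iu(1)}\bar ZZ^{-3}\big)-1.$$

For $u=\vartheta_h:=\vartheta(h\,\cdot)$ we have $Z=(r/h)e^{-ib}$ and $u(1)=a-b$. Applying Fubini's theorem to the even part of $\vartheta$, we get

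$$N=\mathrm{PV}\!\int\frac{\vartheta(h)}{h^2}\,dh+R,\qquad R=\int\frac{\mathcal R(\vartheta_h)}{h^2}\,dh,\qquad E=\int\frac{\mathcal E(\vartheta_h)}{h^2}\,dh. \tag{2.5}$$

The first term is $\mathcal L\theta(s)$, where $\mathcal L=-\pi(-\partial_s^2)^{1/2}$.

Let $|\cdot|_p$ be the $L^p$ norm on $[0,1]$ for Lebesgue measure plus the unit mass at $1$. For $p<\infty$, Fubini's theorem gives

$$\int|\vartheta_h|_p^p\,\frac{dh}{h^2}=\frac32\int|\vartheta(h)|^p\,\frac{dh}{h^2}. \tag{2.6}$$

For $j\ge0$ and $\sum_i1/p_i\le1$, with the convention $u_i=u$ for $i>j$, we have

$$|D^j\mathcal R(u)[u_1,\dots,u_j]|\le C_j\prod_{i=1}^{\max(j,3)}|u_i|_{p_i},\qquad |D^j\mathcal E(u)[u_1,\dots,u_j]|\le C_j\prod_{i=1}^{\max(j,2)}|u_i|_{p_i}. \tag{2.7}$$

Indeed, $|Z|\ge\cos(\Theta/2)$, so the chain rule and Hölder's inequality give the bounds with $j$ factors. The extra factors come from Taylor's formula at $0$: the functional $\mathcal R$ is odd with $D\mathcal R(0)=0$, and $\mathcal E$ is even with $\mathcal E(0)=0$.

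Since $|\vartheta_h|_\infty\le\min(\pi,M_1|h|)$, it follows that

$$|E|\le CM_1,\qquad |N|\le C(1+M_1+M_2),\qquad \|R_s\|_{L^p(ds)}\le CM_1\|\kappa\|_{L^p(ds)}\quad(p=2,\infty). \tag{2.8}$$

The last bound uses (2.7) with exponents $(1,\infty,\infty)$ and Minkowski's inequality.

Define

$$\mu(l)=\sup_{s,\ |h|\le l}|\theta(s+h)-\theta(s)|,\qquad I(\xi)=1+\int_0^\xi\mu(h)\,\frac{dh}h .$$

**Lemma 2.1.** *For points $X,Y$ of the interface, $|v(X)-v(Y)|\le CI(|X-Y|)$. Moreover, $\|v\|_\infty\le CI(1)+C\|\theta\|_{L^2(ds)}$.*

*Proof.* We have $|\mathcal K-\tau(s)/h|\le C\mu(|h|)/|h|$. Let $l\le C|X-Y|$ be the arc distance between the two points. Since $\mu\le\pi$, the part $|h|<2l$ of (2.2) is at most $CI(|X-Y|)$ at either point. The two remaining domains of integration differ by arcs of length $l$, on which the integrands are $O(1/l)$. On their common part, the integrands differ by $O(l/h^2)$. This proves the first bound.

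For the second, the part $|h|<1$ is at most $CI(1)$. For $|h|>1$, use $|\mathcal K-1/h|\le C|\theta(s+h\,\cdot)|_1/|h|$ and the Cauchy–Schwarz inequality. ∎

**Lemma 2.2.** *The excess length $\mathcal J(f)=\int(\sqrt{1+f'^2}-1)\,dx$ is nonincreasing along solutions. As long as $\|f'\|_\infty\le L$,*

$$\|f'(t)\|_2+\|\theta(t)\|_{L^2(ds)}+\|f_t(t)\|_2\le C(L)\|f_0'\|_2. \tag{2.9}$$

*Proof.* Integration by parts gives $\frac d{dt}\mathcal J=-\int g'\cdot v\,dx$. Fix $f$ and regard $v=v[g]$ in (1.1) as a linear function of $g$. It is bounded on $L^2$ by (1.2).

If $g\in C_c^\infty$, then $v[g]$ is the trace of the Stokes single-layer potential $U$ of the force $g'\,dx$. This force has compact support and mean zero. Thus $U$ decays like the inverse distance, and its gradient and pressure decay like the inverse square. Green's formula gives $\int g'\cdot v[g]\,dx=\frac1{4\pi}\int_{\mathbb R^2}|\nabla U|^2\ge0$. By density, the inequality holds for all $g\in H^1$.

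Monotonicity of $\mathcal J$ and (1.2) now give (2.9). ∎

## 3. The calibration

Fix $\omega\le\pi/2$. For $0\le b<\omega$ and $\zeta=\omega-b$, define

$$V(b)=-\frac{\sin^2b\,\cos2\zeta}{2\sin\zeta},\qquad K_1=\frac{\cos(b-2\zeta)}{\sin\zeta},\qquad K_2=\frac{\sin b\,\cos2\zeta}{2\sin^2\zeta},$$

$$P(a,b)=\cos(2a+b)+K_1\sin a+K_2\sin(a+\zeta).$$

Then

$$P(-\zeta,b)=0,\qquad P(b,b)=F_\omega(b)/\sin^2\zeta. \tag{3.1}$$

Since $\frac d{db}(V\sin\zeta)=-\sin b\cos(b-2\zeta)$, formula (2.1) gives

$$\partial_h\Big(\frac{V(b)}r\Big)=-\frac{V\cos a+V'\sin a}{r^2}=\frac{\sin b}{r^2}\big(K_1\sin a+K_2\sin(a+\zeta)\big).$$

Suppose that $\vartheta$ is admissible, $-\omega\le\vartheta\le0$, and $\sup_hb<\omega$. Then $b\ge0$, and $a=b+\vartheta\in[-\zeta,b]$. Also $b=O(h^2)$ near $0$, so $V(b)/r$ tends to zero at $0$ and at $\pm\infty$. Therefore

$$N[\vartheta]=-2\int_{\mathbb R}\frac{\sin b\;P(a,b)}{r^2}\,dh. \tag{3.2}$$

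**Lemma 3.1.** *We have $0<\cos\omega_*\le0.1045$. If $\cos\omega=0.104$, then $F_\omega$ takes a negative value.*

*Proof.* Since $F_{\pi/2}(\pi/6)=-1/8$, we have $\omega_*<\pi/2$. Put $y=\cos\omega$ and $x=\tan b/\sin\omega$. Expansion gives $F_\omega(b)=\sin^2\omega\,\cos^5b\;Q(x)$, where

$$\begin{aligned}Q(x)={}&1+(3y^2-2y-\tfrac32)x+(-10y^3+4y^2+9y-3)x^2+3(1-y^2)(1+2y-4y^2)x^3\\&+3y(1-y^2)(2y^2-y-1)x^4+(1-y^2)^2(y^2+\tfrac12)x^5 .\end{aligned}$$

For $y=0.1045$ and $x\ge0$, rounding the coefficients down gives

$$Q(x)\ge1-1.6763x-2.0273x^2+3.4577x^3-0.3358x^4+0.4998x^5 .$$

Divide by $(x-0.64)^2$ to write the right side as $r_0+r_1(x-0.64)+(x-0.64)^2Q_1(x)$. One finds $r_0>0.00052$ and $0<r_1<0.045$. The cubic $Q_1$ has positive coefficients and $Q_1(0)>2.5$. Since $0.045^2<4\cdot2.5\cdot0.00052$, we get $Q>0$ on $[0,\infty)$.

For $y=0.104$, direct evaluation gives $Q(0.64)<-0.0009$. ∎

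**Lemma 3.2.** *For $\omega=\omega_*$, we have $P(a,b)>0$ whenever $0\le b<\omega$ and $-\zeta<a<b$.*

*Proof.* Fix $b$, and let primes denote $a$-derivatives. We have $P''+P=-3\cos(2a+b)$. By (3.1), $P(-\zeta)=0$ and $P(b)\ge0$.

Where $|2a+b|<\pi/2$, the quotient $P/\cos a$ is a strictly concave function of $\tan a$. It therefore suffices to prove positivity on the two outer pieces, where $|2a+b|\ge\pi/2$. On these pieces $P''+P\ge0$. Variation of constants then gives, for $a$ and $a_0$ in the same piece,

$$P(a)\ge P(a_0)\cos(a-a_0)+P'(a_0)\sin(a-a_0). \tag{3.3}$$

On the left piece take $a_0=-\zeta$. Positivity follows from

$$P'(-\zeta)=\cos b\,\cot\zeta\,(1+2\sin^2\zeta)+\sin b\,\Big(2\sin^2\zeta+\frac1{2\sin^2\zeta}-1\Big)>0 .$$

On the right piece we have $b>\pi/6$, $a>0$, and $0\le2a+b-\pi/2\le\lambda a$, where $\lambda=3-\pi/(2b)$. Since $\sin x/x$ decreases on $(0,\pi)$, this gives $-\cos(2a+b)\le\max(1,\lambda)\sin a$. Hence $P>0$ provided that

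$$\zeta\le\pi/4\quad\text{and}\quad K_1>\max(1,\lambda). \tag{3.4}$$

For fixed $b$, the expression $K_1=\cos b\,\cos2\zeta/\sin\zeta+2\sin b\cos\zeta$ is strictly decreasing in $\zeta\in(0,\pi/2)$. There are three cases.

- Suppose $b\ge\pi/4$. Then $\zeta<\pi/2-b$, so $K_1>3-4\cos^2b\ge\lambda\ge1$. The middle inequality holds because $b\cos^2b$ decreases from $\pi/8$ on $[\pi/4,\pi/2]$. Thus (3.4) holds.
- Suppose $b<\pi/4$ and $K_1>1$. Then $\lambda<1$. Also $\zeta<\pi/4$, since $K_1$ equals $\sqrt2\sin b<1$ at $\zeta=\pi/4$. Again (3.4) holds.
- Suppose $b<\pi/4$ and $K_1\le1$. Then $\zeta>\pi/6$, so $K_2<1$. Hence
$$P'(b)=-2\sin3b+K_1\cos b+K_2\cos\omega\le-\sqrt2+1+0.1045<0,$$
and (3.3) with $a_0=b$ gives positivity. ∎

**Lemma 3.3 (coercivity).** *For every $\omega<\omega_*$ there is $c>0$ such that all admissible $\vartheta$ with $-\omega\le\vartheta\le0$ satisfy*

$$N[\vartheta]\le-c\int|\vartheta|\,\frac{dh}{h^2}.$$

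*Proof.* Use the function $P$ belonging to $\omega_*$. On the compact set $\{0\le b\le\omega,\ b-\omega\le a\le b\}$ it is nonnegative. Since $P(0,0)=1$, it can vanish there only where $a=b>0$. At such points

$$\widetilde P=\sin b\cos a+2\cos b\sin a$$

is positive. Hence $P+\delta\widetilde P\ge c>0$ on the whole set, for some small $\delta>0$.

Since $\partial_h(\sin^2b/r)=-\sin b\,\widetilde P/r^2$, we may replace $P$ by $P+\delta\widetilde P$ in (3.2). Finally, $|r|\sin b=\big|\int_0^h\sin|\vartheta|\big|$ and $|r|\le|h|$. Fubini's theorem gives $\int r^{-2}\sin b\,dh\ge\frac12\int h^{-2}\sin|\vartheta|\,dh$. ∎

**Lemma 3.4 (staircases).** *Suppose that $F_\omega$ takes a negative value. Then there are $H>0$ and a smooth even function $\vartheta:[-H,H]\to[-\omega,0]$, vanishing near $0$, all of whose admissible extensions have $N[\vartheta]>0$.*

*Proof.* Choose $0<b_1<b_2<\omega$ with $F_\omega<0$ on $[b_1,b_2]$. Define an even step function as follows. Set $\vartheta=0$ on $[0,1]$. Then set $\vartheta=-\omega$ until $b$ reaches $b_2$, then $\vartheta=0$ until $b$ falls to $b_1$, and keep alternating. The steps grow geometrically, so this defines $\vartheta$ on all of $\mathbb R$.

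By (3.1), the integrand in (3.2) vanishes on the initial segment and wherever $\vartheta=-\omega$. It is negative on all other steps. Hence $N[\vartheta]>0$.

For any admissible function, the region $|h|>H$ contributes at most $C/H$ to (2.3). Take $H$ large and mollify on $[-H,H]$. Dominated convergence preserves the strict inequality. ∎

Lemmas 3.3 and 3.4 show that $F_\omega\ge0$ for every $\omega\le\omega_*$. With Lemma 3.1 this gives $0.104<\cos\omega_*\le0.1045$, which proves (1.3).

We next extend coercivity to points that are only approximate maxima.

**Lemma 3.5.** *For $\omega<\omega_*$ there are $c,C>0$ with the following property. Let $\vartheta$ be admissible with $\vartheta'(0)=p$. Let $\xi>0$ satisfy $|p|\xi\le c$, and put $\chi(h)=ph\,\mathbf 1_{|h|<\xi}$. Then*

$$N[\vartheta]\le-c\int\frac{|\vartheta-\chi|}{h^2}\,dh+C\int\frac{(\vartheta-\chi)_++(-\omega-\vartheta)_+}{h^2}\,dh+C|p| .$$

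*Proof.* Fix $\omega'\in(\omega,\omega_*)$ and take $c\le\min(1,\omega'-\omega)$. Put

$$\phi=\max\big(-\omega',\min(0,\vartheta-\chi)\big),\qquad \psi=\vartheta-\chi-\phi .$$

Then $\phi$ is admissible, and $|\psi|\le(\vartheta-\chi)_++(-\omega-\vartheta)_+$.

Apply (2.7) with exponents $(3,3,3)$ along the segment from $\phi_h$ to $\vartheta_h$. Young's inequality gives, for any $\delta>0$,

$$|\mathcal R(\vartheta_h)-\mathcal R(\phi_h)|\le\delta|\phi_h|_3^3+C_\delta\big(|\psi_h|_3^3+|\chi_h|_3^3\big).$$

The functions $\phi$ and $\psi$ are bounded, $\chi$ is odd, and $\int|\chi|^3h^{-2}dh\le|p|$. By (2.5) and (2.6),

$$N[\vartheta]\le N[\phi]+C\delta\int\frac{|\phi|}{h^2}\,dh+C_\delta\int\frac{|\psi|}{h^2}\,dh+C_\delta|p| .$$

Apply Lemma 3.3 to $\phi$, choose $\delta$ small, and use $|\phi|\ge|\vartheta-\chi|-|\psi|$. ∎

## 4. A priori estimates

**Proposition 4.1.** *Let $\omega<\omega_*$. There is an increasing concave function $\rho$, depending only on $\omega$ and $\Theta$, with $\rho(0)=0$ and $\int_0^1\rho(\xi)\,d\xi/\xi<\infty$, such that the following holds. If a solution satisfies $\operatorname{osc}_\infty f\le\Theta$ and $\operatorname{osc}_\ell f\le\omega$ on $[0,T]$, then*

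$$|\theta(X,t)-\theta(Y,t)|\le\rho(|X-Y|/t)$$

*for all points $X,Y$ of the interface and all $0<t\le\min(T,\ell)$.*

*Proof.* Let $\varepsilon\in(0,1/4)$ be small. Let $m$ solve

$$\xi m'=\varepsilon\log(1+m),\qquad m(1)=\exp(\pi/\varepsilon)-1,$$

on $(0,\infty)$, and put $\rho=\varepsilon\log(1+m)$. Then $m(0+)=0$, and

$$\rho(1)=\pi,\qquad m(\xi)=\int_0^\xi\rho(h)\,\frac{dh}h,\qquad \xi\rho'=\frac{\varepsilon\rho}{1+m}. \tag{4.1}$$

Consequently both $\rho(\xi)\xi^{-\varepsilon}$ and $\rho'$ are decreasing.

*First contact.* By starting at a time $t_0>0$ and letting $t_0\downarrow0$, we may assume that $f$ is smooth up to $t=0$. We may also assume $T\le\ell$. Consider the triples $(X,Y,t)$ with $X\ne Y$ at which the strict inequality fails.

At such a triple, $\xi:=|X-Y|<t$, because $\rho(1)=\pi$. Since $\theta$ is Lipschitz and $\rho(\xi/t)\ge\pi(\xi/T)^\varepsilon$, the distance $\xi$ is bounded below. As $\theta$ decays uniformly at infinity, these triples form a compact set.

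Suppose the set is nonempty, and choose a triple with minimal $t$. At this time the weak inequality holds for all pairs. After relabelling,

$$A:=\theta(X)-\theta(Y)=\rho(\xi/t),\qquad A\le\omega .$$

Put $p_0=t^{-1}\rho'(\xi/t)$. Since $\mu(h)\le\rho(h/t)$, (4.1) gives

$$p_0I(\xi)\le\varepsilon A/\xi. \tag{4.2}$$

Follow the particles through $X$ and $Y$. Minimality of $t$ and Lemma 2.1 give

$$N(X)-N(Y)\ge-p_0\big(|v(X)-v(Y)|+\xi/t\big)\ge-C\varepsilon A/\xi. \tag{4.3}$$

*Dissipation.* Let $\vartheta_X$ be the angle increment based at $X$, and put $\nu=(X-Y)/\xi$. Concavity of $\rho$ and the bound $|w-h\tau(X)|\le|h|\mu(|h|)$ give

$$\vartheta_X(h)\le p_0\big(|X+w-Y|-\xi\big)\le p_0\Big(h\,\tau(X)\cdot\nu+|h|\mu(|h|)+\frac{h^2}{2\xi}\Big).$$

Thus $p:=\vartheta_X'(0)=p_0\,\tau(X)\cdot\nu$, and $|p|\xi\le\varepsilon A$. Let $\chi_X=ph\,\mathbf 1_{|h|<\xi}$. We estimate the error integral in Lemma 3.5.

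For $|h|<\xi$ we have $\vartheta_X\ge-A\ge-\omega$. By the last display, this region contributes at most $2p_0I(\xi)$.

For $|h|\ge\xi$, both $(\vartheta_X)_+$ and $(-\omega-\vartheta_X)_+$ are at most

$$\rho(2|h|/t)-A\le A\big((2|h|/\xi)^\varepsilon-1\big).$$

This region contributes at most $\frac{4A}\xi\big(\frac{2^\varepsilon}{1-\varepsilon}-1\big)\le C\varepsilon A/\xi$. Therefore, by (4.2),

$$N(X)\le-c\int\frac{|\vartheta_X-\chi_X|}{h^2}\,dh+\frac{C\varepsilon A}\xi .$$

The same argument applied to $-\vartheta_Y$ gives the analogous bound for $-N(Y)$.

At each point $W$ of the arc joining $X$ and $Y$,

$$|\theta(W)-\theta(X)|+|\theta(W)-\theta(Y)|\ge A,$$

while $|\chi_X|,|\chi_Y|\le\varepsilon A$. The arc has length $l\le C\xi$, so the two integrals sum to at least $(1-2\varepsilon)A/l$. Hence

$$N(X)-N(Y)\le-(c-C\varepsilon)A/\xi .$$

The constants do not depend on $\varepsilon$. For small $\varepsilon$ this contradicts (4.3). ∎

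For $t>0$, each $M_k$ is an attained maximum and is locally Lipschitz in time. Wherever $M_k'$ exists, it can be computed along a particle through a maximum point. We will also use the elementary implication

$$y'\le-y^2/A+By\ \text{ on }[t/2,t]\quad\Longrightarrow\quad y(t)\le A(B+2/t). \tag{4.4}$$

**Lemma 4.2.** *The following hold for almost every $t>0$, with constants depending only on $\Theta$ and, in (c), on $K$ and $k$.*

(a) $M_1'\le CM_1^2$.

(b) *There is $\eta_0>0$ such that $\mu(l)\le\eta\le\eta_0$ implies $M_1'\le-M_1^2/(16\eta)+CM_1/l$.*

(c) *If $k\ge2$ and $M_1,\dots,M_{k-1}\le K$, then $M_k'\le-cM_k^2+C(1+M_k)$.*

*Proof.* By (2.4) and (2.5),

$$D_t\partial_s^k\theta=\mathcal L\partial_s^k\theta+\partial_s^kR-\sum_{j=1}^k\binom kj(\partial_s^{j-1}E)\,\partial_s^{k+1-j}\theta. \tag{4.5}$$

Consider a point where $\partial_s^k\theta=M_k$; the other sign is symmetric. There

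$$\mathcal D_k:=-\mathcal L\partial_s^k\theta=\int|\partial_s^k\theta(s+h)-\partial_s^k\theta(s)|\,\frac{dh}{h^2}\ge0 .$$

Part (a) now follows from (2.8).

For (b), split the integrals at $|h|=l$. By (2.6) and (2.7),

$$|R_s|\le C\eta^2\mathcal D_1+CM_1/l,\qquad |E|\le C\eta M_1+C/l .$$

If $l_1:=2\eta/M_1\le l$, then $\int_0^{l_1}(M_1-\kappa(s+h))\,dh\ge\eta$, so $\mathcal D_1\ge\eta/l_1^2=M_1^2/(4\eta)$. If $l_1>l$, then $M_1^2/(4\eta)\le M_1/l$. In both cases $\mathcal D_1\ge M_1^2/(4\eta)-M_1/l$. This gives (b) for small $\eta_0$.

For (c), the same argument with $l_1=4M_{k-1}/M_k$ gives $\mathcal D_k\ge M_k^2/(8M_{k-1})$. To bound the other terms, note that

$$|\partial_s^i\vartheta_h|_\infty\le\min(2M_i,|h|M_{i+1}).$$

By (2.7), $\partial_s^k\mathcal R(\vartheta_h)$ is bounded by a sum of products of at least three such factors, whose orders $i_1\ge i_2\ge i_3\ge\dots$ sum to $k$. If $i_1=k$, all other orders are zero. Otherwise $i_1,i_2\le k-1$ and $i_3\le k-2$. In either case, taking a power of $|h|$ from the second and third factors bounds the product by $C(1+M_k)\min(1,h^2)$. Hence $|\partial_s^kR|\le C(1+M_k)$.

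For $j\le k$, each product bounding $\partial_s^{j-1}\mathcal E(\vartheta_h)$ has at least two factors, with $i_1\le j-1$ and $i_2\le k-2$. Taking a power of $|h|$ from each gives $|\partial_s^{j-1}E|\le C(1+M_j)$. Substitution in (4.5) proves (c). ∎

**Corollary 4.3.** *Suppose a solution satisfies $\|f'\|_\infty\le L$ and $\operatorname{osc}_\ell f\le\omega<\omega_*$ on $[0,T]$. Then for $0<t\le\min(T,\ell)$ and $k\ge1$,*

$$\|\partial_x^{k+1}f(t)\|_\infty\le C_kt^{-k},\qquad \|f''(t)\|_2\le C\|f_0'\|_2\,t^{-1}, \tag{4.6}$$

*with constants depending only on $L,\omega,k$. Moreover, Theorem 1(c) holds for the solutions of Theorem MP.*

*Proof.* By Proposition 4.1, $\mu(ct)\le\eta_0$ throughout $[t/2,t]$ for some $c>0$. Lemma 4.2(b) and (4.4) give $M_1(t)\le C/t$. Rescale to $t=1$ and apply Lemma 4.2(c) inductively to get $M_k(t)\le C_kt^{-k}$. Since $\partial_x=(\cos\theta)^{-1}\partial_s$, the first estimate follows.

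Next let $y=\|\kappa\|_{L^2(ds)}$. By (2.4) and (2.5),

$$(y^2)'=\int\big(2\kappa\mathcal L\kappa+2\kappa R_s-E\kappa^2\big)\,ds .$$

Use (2.8) and the interpolation inequality $y^3\le\|\theta\|_{L^2(ds)}\|\kappa\|_{\dot H^{1/2}}^2$. They give

$$y'\le-cy^2/\|\theta\|_{L^2(ds)}+CM_1y .$$

Now (2.9) and (4.4) give the second estimate.

Finally, suppose that $T_+<\infty$ and both alternatives in Theorem 1(c) fail. Apply (2.9) and (4.6) from an initial time close to $T_+$. They bound $f$ in $H^2$ near $T_+$, contradicting Theorem MP. ∎

**Proposition 4.4 (barriers).** *Let $B>0$, and let $\psi_\pm\in C^2\cap W^{2,\infty}(\mathbb R)$ satisfy $\|\psi_\pm\|_\infty<\pi/2$ and $\sup(\psi_+-\psi_-)<\omega_*$. There are $T,C,L>0$ and $\omega<\omega_*$ with the following property. If $f_0\in H^\gamma$, $\|f_0'\|_2\le B$ and $\psi_-\le\theta_0\le\psi_+$, then $T_+>T$, and on $[0,T]$*

$$\psi_--C\sqrt t\le\theta(\cdot,t)\le\psi_++C\sqrt t,\qquad \|f'\|_\infty\le L,\qquad \operatorname{osc}_Tf\le\omega .$$

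*Proof.* Choose $\eta>0$ with $\|\psi_\pm\|_\infty+\eta<\pi/2$ and $\omega:=\sup(\psi_+-\psi_-)+3\eta<\omega_*$. Choose $\ell\le1$ with $\ell\|\psi_\pm'\|_\infty\le\min(\eta,c)$, where $c$ comes from Lemma 3.5.

Work on the maximal initial interval in $[0,\min(\ell,T_+))$ on which $\psi_--\eta\le\theta\le\psi_++\eta$. There the slope is bounded and $\operatorname{osc}_\ell f\le\omega$. Proposition 4.1 gives $\mu(h)\le\min(\pi,\rho(h/t))$. By Lemmas 2.1 and 2.2,

$$I(1)+\|v\|_\infty\le C(1+|\log t|)\le Ct^{-1/2}.$$

If $\sup(\theta-\psi_+)$ is positive, it is attained, because $\psi_+\ge\theta_0$ and both $\theta$ and $\theta_0$ vanish at infinity. At a maximum point we have $\theta_x=\psi_+'$ and

$$\vartheta(h)\le ph+C|h|\mu(|h|)+Ch^2,\qquad p=\psi_+'\cos\theta .$$

Also $\vartheta\ge-\omega$ for $|h|\le\ell$. Lemma 3.5 with $\xi=\ell$ gives $N\le CI(1)$. At that point, therefore,

$$\theta_t=N-v_1\psi_+'\le Ct^{-1/2}.$$

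Integration gives the upper barrier, and the lower one is symmetric. Choose $T<\ell$ with $C\sqrt T<\eta$. By continuity and Corollary 4.3, the interval under consideration extends beyond $T$. ∎

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 1(a)

Choose $l>0$ with $\operatorname{osc}_{6l}f_0<\omega_*$. Let $j_l$ be a nonnegative mollifier supported in $[-l,l]$. Let $\psi_+$ and $\psi_-$ be the convolutions with $j_l$ of

$$x\mapsto\operatorname*{ess\,sup}_{[x-2l,x+2l]}\theta_0\qquad\text{and}\qquad x\mapsto\operatorname*{ess\,inf}_{[x-2l,x+2l]}\theta_0 .$$

Then $\psi_+-\psi_-\le\operatorname{osc}_{6l}f_0$. For $1/n\le l$, the angle of $f_0^n=j_{1/n}*f_0$ lies between $\psi_-$ and $\psi_+$. By Proposition 4.4, the corresponding solutions $f^n$ exist on a common interval $[0,T]$. They have uniformly bounded slopes and satisfy (2.9) and (4.6) uniformly.

A subsequence converges in $C([0,T],L^2_{\rm loc})$ to some $f$ obeying the same bounds. For each $t>0$, the convergence also holds in $C^1_{\rm loc}$. In the integrals (1.2) that make up $v$, the region $|x-y|<\delta$ contributes $O(\delta)$ by (4.6). The region $|x-y|>1/\delta$ contributes $O(\sqrt\delta)$ by (2.9). Hence $\Psi(f^n(t))\to\Psi(f(t))$ pointwise, and so weakly in $L^2$. It follows that $f(t)=f_0+\int_0^t\Psi(f)$.

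The limit is Lipschitz in time with values in $L^2$, and it is locally bounded in $H^2$ for $t>0$. Thus $f\in C((0,T],H^\gamma)$, and the equation gives $f\in C^1((0,T],H^{\gamma-1})$. By Theorem MP, $f$ is smooth for $t>0$.

As $t\downarrow0$, we have $f'(t)\rightharpoonup f_0'$ in $L^2$. Lemma 2.2 and Fatou's lemma give $\mathcal J(f(t))\le\mathcal J(f_0)$. Uniform convexity of $\sqrt{1+p^2}$ on bounded sets gives

$$c\|f'(t)-f_0'\|_2^2\le\mathcal J(f(t))-\mathcal J(f_0)-\int\sin\theta_0\,(f'(t)-f_0')\,dx. \tag{5.1}$$

Therefore $f(t)\to f_0$ in $H^1$. ∎

### A stability estimate

**Lemma 5.1.** *Let $f_1,f_2\in H^\infty$ satisfy $\|f_i'\|_\infty\le L$, $\|f_i''\|_\infty\le M$ and $\|f_i'''\|_\infty\le M^2$. Then*

$$\int\big(\Psi(f_1)-\Psi(f_2)\big)(f_1-f_2)\,dx\le C(L)\,M\,\|f_1-f_2\|_2^2 .$$

*Proof.* By scaling we may take $M=1$. The hypotheses are preserved by convex combinations. It thus suffices to prove $\int\varphi\,D\Psi(f)\varphi\,dx\le C\|\varphi\|_2^2$ for $\varphi\in H^\infty$ and every $f$ satisfying them.

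In graph coordinates, (2.2) gives

$$\Psi(f)(x)=\mathrm{PV}\!\int\frac{q-f'(x)}{y-x}\,S(f'(y),q)\,dy,\qquad S(p,q)=\frac{(1-p^2)(1-q^2)+4pq}{(1+p^2)^{1/2}(1+q^2)^2}.$$

Hence

$$D\Psi(f)\varphi=-v_1\varphi'+\mathrm{PV}\!\int\frac{S+(q-f'(x))S_q}{(y-x)^2}\big(\varphi(y)-\varphi(x)\big)dy+\int\frac{q-f'(x)}{y-x}\,S_p\,\varphi'(y)\,dy .$$

The first term contributes $\frac12\int v_1'\varphi^2$, and $v_1'$ is bounded by (2.8).

In the second term, the numerator is bounded. It equals $\cos\theta(x)+c(x)(y-x)+O(|y-x|^2)$ with $c$ bounded. So this term is the sum of $\cos\theta\,\mathcal L\varphi$ (with $\mathcal L$ acting in $x$), a bounded multiple of a truncated Hilbert transform, and an integral with kernel $O((1+|x-y|)^{-2})$. The last two are bounded on $L^2$. For the first, the pointwise inequality $2\varphi\mathcal L\varphi\le\mathcal L(\varphi^2)$ gives

$$\int\cos\theta\;\varphi\,\mathcal L\varphi\,dx\le\frac12\int\varphi^2\,\mathcal L(\cos\theta)\,dx\le C\|\varphi\|_2^2 .$$

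In the third term, integrate by parts. The resulting kernel is

$$-\frac{(q-f'(x))\,S_{pp}\,f''(y)}{y-x}+O\big((1+|x-y|)^{-2}\big).$$

Its first part defines a sum of operators (1.2), composed with multiplications by bounded functions. So the third term is bounded on $L^2$ as well. ∎

### Proof of Theorem 1(b) and (c)

Let $f_0\in\mathcal X_0$. For small $\delta>0$, choose $\psi\in C_c^\infty$ with $\|\theta_0-\psi\|_\infty<\delta$, and use the barriers $\psi\pm\delta$. Proposition 4.4 gives, for small $t$,

$$\|\theta(t)-\psi\|_\infty\le\delta+C_\delta\sqrt t. \tag{5.2}$$

This holds for the approximations $f^n$ with $n$ large, and hence for their limit. Since $\delta$ is arbitrary, the limit is an $\mathcal X_0$-solution.

Now consider any $\mathcal X_0$-solution whose datum lies in a small neighbourhood of $f_0$. Apply Proposition 4.4 at initial times $t_0\downarrow0$. All these solutions extend to a common interval $[0,T]$ and satisfy (5.2). For small $\delta$, and after decreasing $T$, they satisfy

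$$\|f'\|_\infty\le\|f_0'\|_\infty+1,\qquad \operatorname{osc}_Tf\le5\delta .$$

Lemma 4.2(b) and (4.4) give $\|f''(t)\|_\infty\le C\delta/t$, while (4.6) gives $\|\partial_x^4f(t)\|_\infty\le Ct^{-3}$. These constants do not depend on $\delta$. By interpolation, Lemma 5.1 applies with $M=C\delta^{1/4}/t$.

Fix $\delta$ small enough. For any two such solutions, $y=\|f_1-f_2\|_2$ then satisfies

$$y'\le\frac y{2t},\qquad y(t)\le y(0)+Ct, \tag{5.3}$$

where the second bound comes from (2.9). Thus $y(t)\le(y(0)+Ct_0)\sqrt{t/t_0}$ for $0<t_0\le t$. Take $t_0=\min(t,y(0))$, or let $t_0\downarrow0$ if $y(0)=0$. This gives

$$y(t)\le C\big(y(0)+\sqrt{t\,y(0)}\big). \tag{5.4}$$

Uniqueness follows near $t=0$, and Theorem MP gives it afterwards.

For continuous dependence, let $f_0^n\to f_0$ in $\mathcal X_0$ and $t_n\to t\in[0,T]$. If $t>0$, interpolation between (5.4) and (4.6) gives $f^n(t_n)\to f(t)$ in $H^\gamma$. If $t=0$, then (5.2), for arbitrary $\delta$, gives uniform convergence of the slopes. In that case Lemma 2.2 and (5.1) give convergence in $H^1$. Hence $f^n\to f$ in $C([0,T],\mathcal X_0)$. At later times, use the semiflow of Theorem MP.

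The solutions of Theorem MP are $\mathcal X_0$-solutions, and every solution is of that type for $t>0$. This proves the last assertion of (b). Part (c) follows from Corollary 4.3. ∎

### Proof of Theorem 2

First let $f_0\in H^\gamma$. As long as $\operatorname{osc}_\infty f<\omega_*$, Lemma 3.3 gives $N\le0$ at every maximum of $\theta$, and $N\ge0$ at every minimum. So $\max\theta$ is nonincreasing and $\min\theta$ is nondecreasing. By continuity, this persists on $[0,T_+)$.

Since $\theta$ vanishes at infinity, $|\theta|\le\omega<\pi/2$. Corollary 4.3, with $\ell=\infty$, gives $T_+=\infty$ and the first two estimates. The third follows from (2.9) and $\|f'\|_\infty^2\le\|f'\|_2\|f''\|_2$.

For $f_0\in\mathcal X$, mollification preserves the bounds $\operatorname{ess\,inf}f_0'\le f'\le\operatorname{ess\,sup}f_0'$. The compactness argument for Theorem 1(a) therefore works on every finite time interval. It gives a global solution with these slope bounds and the stated estimates. Monotonicity at positive times follows from the case already treated.

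Finally, let $f_0\in\mathcal X_0$ with $\operatorname{osc}_\infty f_0=\omega_*$. Approximate $f_0$ by $\lambda f_0$ with $\lambda\uparrow1$. Continuous dependence gives the monotonicity of $\max\theta$ and $\min\theta$ on $[0,T_+)$.

Suppose that $\operatorname{osc}_\infty f(t)=\omega_*$ at some $t>0$, and consider a maximum point of $\theta$. Since $f(t)$ is nonzero and decays, $\min\theta<0<\max\theta$. We have $b<\omega_*$ for every $h$, and $b\to\max\theta<\omega_*$ as $|h|\to\infty$. Hence (3.2) applies. The continuous function $\vartheta$ takes values in $(-\omega_*,0)$ on an open set, so Lemma 3.2 gives $N<0$.

The oscillation therefore cannot stay equal to $\omega_*$ on a time interval. It drops below $\omega_*$ at once, and the solution is global. ∎

## 6. Proof of Theorem 3

### Part (a)

Put $\alpha=\arctan L$ and $\Theta=\max(2\alpha,\pi/2)$. Choose $\omega$ with $\omega_*<\omega\le\min(2\alpha,\pi/2)$. By the definition of $\omega_*$, Lemma 3.4 applies to $\omega$.

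Take the arc through the origin with tangent angle $\alpha+\vartheta\in[-\alpha,\alpha]$. Extend it smoothly, keeping the angle in $[-\alpha,\alpha]$, so that both ends eventually lie on the $x$-axis. The result is the graph of some $f_0\in C_c^\infty$ with $\|f_0'\|_\infty=L$ and $f_0'=L$ near $0$. Moreover,

$$\partial_x\Psi(f_0)(0)=(1+L^2)N>0 .$$

The solution belongs to $C^1([0,T_+),L^\infty)$. For small fixed $x>0$, the quotient $(f(x,t)-f(0,t))/x$ therefore equals $L$ at $t=0$ and has positive time derivative there. ∎

### Part (b)

*Step 1: if $f_0\in H^\infty$, then $f(t)\to f_0$ in every $W^{k,\infty}$ as $t\downarrow0$.*

The map $\Psi$ is smooth and commutes with translations. So $\Psi$ and its derivatives send arguments in $H^\infty$ to $H^\infty$. For each $n$, solving for Taylor coefficients gives a polynomial $\tilde f(t)$ with coefficients in $H^\infty$ such that

$$\tilde f(0)=f_0,\qquad \|\tilde f_t-\Psi(\tilde f)\|_2=O(t^n).$$

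As in (5.3), the function $y=\|f-\tilde f\|_2$ is $O(t)$ and satisfies $y'\le y/(2t)+Ct^n$ for small $t$. Hence $y=O(t^{n+1})$. Interpolate with (4.6), taking $n$ large in terms of $k$, to obtain the claim.

*Step 2: the data.*

Apply Lemma 3.4 with $\omega=\pi/2$ and $\Theta=9\pi/10$. Take the arc through the origin with tangent angle $\pi/2+\vartheta$. Extend it to a smooth curve $\Gamma$ whose angle lies in $[-\pi/4,\pi/2]$ and whose ends lie on the $x$-axis. At the origin, the tangent of $\Gamma$ is vertical and $N$ has a value $N_0>0$.

For small $\varepsilon>0$, the shear $(x,y)\mapsto(x+\varepsilon y,y)$ maps $\Gamma$ onto the graph of some $f_0^\varepsilon\in C_c^\infty$. The angle of this graph at the origin is at least $\pi/2-\varepsilon$, and its oscillation is at most $4\pi/5$. Its norms $M_1$ and $M_2$ are bounded independently of $\varepsilon$.

*Step 3: uniform estimates.*

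The constants in (2.8) and Lemma 4.2 depend on $\Theta$ but not on the slope. By Step 1 and a continuity argument, there are $t_1,C>0$, independent of $\varepsilon$, such that

$$\operatorname{osc}_\infty f\le\Theta,\qquad M_1+M_2+\|N\|_\infty+\|E\|_\infty\le C\qquad\text{for }0<t<\min(t_1,T_+). \tag{6.1}$$

Let $\vartheta^{\varepsilon,t}$ be the angle increment based at the particle that starts from the origin. By (2.4) and (6.1),

$$|\vartheta^{\varepsilon,t}(h)-\vartheta^{\varepsilon,0}(h)|\le Ct(1+|h|).$$

Thus, as $(\varepsilon,t)\to(0,0)$ with $t<T_+$, the function $\vartheta^{\varepsilon,t}$ converges pointwise to the angle increment of $\Gamma$. After symmetrizing in $h$, the integrands in (2.5) are dominated by $C\min(1,h^{-2})$. Hence $N[\vartheta^{\varepsilon,t}]\to N_0$.

After decreasing $t_1$, we therefore have $N\ge N_0/2$ along this particle, for all small $\varepsilon$ and all $0<t<\min(t_1,T_+)$.

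*Step 4: breakdown.*

While the solution exists it is a graph. So along the particle,

$$\frac\pi2>\theta\ge\frac\pi2-\varepsilon+\frac{N_0t}2\qquad\text{for }t<\min(t_1,T_+).$$

For $\varepsilon<N_0t_1/2$, this forces $T_+\le2\varepsilon/N_0<t_1$. By (6.1), the curvature stays bounded up to $T_+$.

If the slope also stayed bounded, then $\theta_x$ would be bounded, contradicting Theorem 1(c). Finally, $\|\theta(t)\|_\infty$ is Lipschitz in time by (6.1), so it has a limit at $T_+$. That limit must be $\pi/2$, and therefore $\|f'(t)\|_\infty\to\infty$. ∎
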